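\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fail}{\texttt{FAIL}}
\newcommand{\palette}{\textsc{Palette}}
\newcommand{\cascade}{\textsc{Cascade}}
\DeclareMathOperator{\dom}{dom}

\title{Parameter-Free Online Graph Coloring in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online graph coloring, the vertices of an unknown graph $G$ appear one at a time, and each must immediately receive a color different from those of its earlier neighbors. The number of colors used is compared with the chromatic number $\chi(G)$. If an adversary orders the $n$ vertices, every algorithm has competitive ratio $\Omega(n/\log^2 n)$. We study the problem when the graph is arbitrary and the order is uniformly random.

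Random order was recently shown to help, but the best competitive ratio known for general graphs is still polynomial, namely $\widetilde O(n^{2/3})$. The algorithm that attains it must also be told $n$ in advance.

We give a deterministic $O(\log^2 n)$-competitive algorithm that is \emph{parameter-free}: it knows neither $n$ nor $\chi(G)$. Like the algorithm of Etgar, Gilbert, Liu and McGregor for triangle counting, it cuts the input into segments and runs a \emph{verified} subroutine on each. Our subroutine colors a vertex only if the choice passes a test on an earlier part of the input, and otherwise declares failure. We also prove that every randomized algorithm has competitive ratio $\Omega((\log n/\log\log n)^2)$. The optimal ratio in random order is therefore $(\log n)^{2+o(1)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{online graph coloring problem} asks for a proper coloring of a graph $G=(V,E)$ that is revealed one vertex at a time. A vertex arrives together with its edges to earlier vertices and must be colored at once and for good. This is a basic model of allocation under conflicts, such as giving frequencies to interfering transmitters or time slots to incompatible tasks, and it is one of the oldest problems in online computation~\cite{LST89,Vis92,HS94,Hal97}.

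Against an adversarial order almost nothing can be done. Using a new color for each of the $n$ vertices is $n$-competitive, and Halld\'orsson and Szegedy~\cite{HS94} showed that every algorithm, even one with randomness and unlimited computation, has ratio $\Omega(n/\log^2 n)$. It is natural to ask how much of this hardness is due to the order. In the \emph{random-order model} the adversary still chooses the graph, but its vertices are shuffled uniformly.

Shuffling does not rescue the greedy algorithm~\cite{Kuc91}. Very recently, however, Yoneda and Yoneda~\cite{YY26} separated the two models. Given $n$ and $k$, their algorithm colors any $k$-colorable graph with $O(k^3\log^2k\log^4n)$ colors in expectation. Given only $n$, they obtain a competitive ratio of $\widetilde O(n^{2/3})$. To our knowledge these are the best bounds so far, and they leave open whether the optimal ratio is polynomial in $n$.

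An obvious strategy is to color a prefix of the input optimally and extend that coloring to later arrivals. Unfortunately the prefix may have many optimal colorings, most of which say nothing about the rest of the graph. An algorithm that commits to one of them learns of its mistake only after its colors have become unusable.

Etgar, Gilbert, Liu and McGregor~\cite{EGLM26} faced a similar risk in streaming triangle counting, where a wrong guess of the triangle count silently produces a wrong estimate. They made their subroutine \emph{verified}, so that it either returns a trustworthy answer or reports \fail. They then ran it on the segments of a random-order stream, each of which is a sample of the whole input. These two ideas have analogues in our algorithm for online coloring.

\subsection{Our Results and Technical Overview}

Our main result determines the optimal competitive ratio up to a factor $O((\log\log n)^2)$.

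\begin{theorem}[Main Result, informal]
There is a deterministic online algorithm that colors every $n$-vertex graph $G$ presented in random order with
\[
O\big(\chi(G)\log^2 n\big)
\]
colors, both in expectation and with high probability. It is given neither $n$ nor $\chi(G)$. Conversely, every randomized online algorithm has competitive ratio $\Omega\big((\log n/\log\log n)^2\big)$ in random order, even if it knows $n$.
\end{theorem}

The formal statements are Theorems~\ref{thm:main} and~\ref{thm:lower}. The upper bound improves both results of~\cite{YY26} quoted above, the first of them for every $k\ge2$. As is usual in competitive analysis, we do not limit computation, and our algorithm takes exponential time. A polynomial-time algorithm with this ratio would imply $\mathrm{NP}\subseteq\mathrm{BPP}$, because approximating the chromatic number within $n^{1-\varepsilon}$ is NP-hard~\cite{Zuc07}.

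\paragraph{Verified coloring.}
Our building block is a \emph{palette} of $q\le\chi(G)+1$ colors, equipped with a reference set $S$ of $t$ earlier vertices. The \emph{score} of the palette is the probability that the coloring it has made so far extends to a random subset of $S$ of size $\Theta(t)$. The palette colors a new vertex if it can do so while keeping a $1/(8q)$ fraction of its score. Otherwise it returns \fail.

The technical core of the paper shows that this test on $S$ predicts what happens outside $S$. A palette that has colored $p$ vertices fails on only an $O(p\log n/t)$ fraction of the graph. This holds however those $p$ vertices were selected. We state the guarantee in Section~\ref{sec:verified} and prove it in Appendix~\ref{app:verified}.

\paragraph{Segmentation and the cascade of palettes.}
We cut the input into $O(\log n)$ segments, each of length proportional to the prefix before it. In each segment we offer every vertex to a sequence of fresh palettes until one accepts. A palette receives a vertex only when its predecessor fails, so it fills at a rate proportional to the current contents of its predecessor. This recurrence has factorial decay, and $O(\log n)$ palettes suffice for a segment. The details are in Sections~\ref{sec:segment} and~\ref{sec:main}.

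\paragraph{Lower bound.}
Both logarithms are needed, up to $\log\log n$ factors. For $r=\Theta(\log n/\log\log n)$, we build a gadget out of $r$ forests that forces $r^2$ colors within a single time scale. We place such gadgets at $r$ different scales. An offline coloring shares colors between scales according to $r$ hidden bits, and needs only $O(r)$ colors in total.

In random order, some vertices meant for late scales arrive early and could reveal the bits. We therefore add bipartite decoys for every wrong prefix of the bit string, and show that a sparse sample of a decoy looks like a sparse sample of a real gadget. An online algorithm can then reuse a color at only a constant number of scales on average, so it needs $\Omega(r^3)$ colors. This is proved in Section~\ref{sec:lower}.

\section{Preliminaries}

\subsection{Definitions and Problem Statement}

Let $G=(V,E)$ be a simple graph with $n$ vertices. We write $G[T]$ for the subgraph induced by $T$, and $T+v$ and $T-v$ for $T\cup\{v\}$ and $T\setminus\{v\}$. We let $[q]=\{1,\dots,q\}$, and $\log$ has base $2$.

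The vertices arrive in a uniformly random order. When a vertex arrives, the algorithm sees its edges to earlier vertices and irrevocably gives it a color that none of those neighbors has.

\begin{definition}[Competitive ratio]
An algorithm is $\alpha(n)$-\emph{competitive} if on every $n$-vertex graph $G$ it uses at most $\alpha(n)\chi(G)$ colors in expectation over the order and its own coins. It is \emph{parameter-free} if it receives no information about $G$ in advance, not even $n$.
\end{definition}

Apart from standard inequalities, our proofs use only the following result.

\begin{theorem}[Hoeffding {\cite[Theorem 4]{Hoe63}}]\label{thm:hoeffding}
Let $X$ be the sum of $j$ numbers drawn uniformly without replacement from a finite list, and let $X'$ be the sum of $j$ numbers drawn with replacement from the same list. Then $\E f(X)\le\E f(X')$ for every continuous convex function $f$.
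\end{theorem}

\subsection{Related results}

In the adversarial model, Lov\'asz, Saks and Trotter~\cite{LST89} gave a deterministic $O(n/\log^*n)$-competitive algorithm. Randomization improves this to $O(n/\log n)$~\cite{Vis92,Hal97}, which is close to the lower bound of~\cite{HS94}. For fixed $k$, Vishwanathan~\cite{Vis92} showed that $k$-colorable graphs can require $\Omega(\log^{k-1}n)$ colors.

In the random-order model, the closest work is~\cite{YY26}. Bosek et al.~\cite{BGLP24} showed that the greedy algorithm uses $\Theta(\log n/\log\log n)$ colors on the worst forests. Gupta, Kehne and Levin~\cite{GKL21} gave an $O(\log(mn))$-competitive algorithm for set cover with $m$ sets. That result does not give a useful bound here, since a graph can have exponentially many independent sets. We know of no earlier superlogarithmic lower bound on the competitive ratio of arbitrary algorithms in this model.

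Several of our techniques have precedents. Our design resembles that of~\cite{EGLM26} described above, though we use none of its theorems. Our score is in the spirit of Rubinstein's potential for prophet and secretary problems with downward-closed constraints~\cite{Rub16}, where an element is accepted if the chance of completing a large solution does not drop too much. There the constraints are known in advance, while ours must be inferred from a sample. For that inference we use backwards analysis~\cite{Sei93} and a union bound over short descriptions, as in sample compression~\cite{LW86}.

In the lower bound, letting a vertex have several candidate colors and disclosing the true one afterwards comes from~\cite{HS94}. Putting all continuations of an adversary into one graph appears in~\cite{Hal00}. Im et al.~\cite{IKLPP24} use layers of very different sizes, time windows and geometric time scales to impose an order on random arrivals. That bipartiteness cannot be detected until a cycle is seen is familiar from property testing~\cite{GR02}.

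\section{Warmup}

\subsection{Verified Coloring}\label{sec:verified}

Let $t$ be a positive multiple of $8$ with $2t<n$. Fix a \emph{reference set} $S\subseteq V$ of size $t$, and let $q=\chi(G[S])+1$. A \emph{state} is a map $P$ from a set $\dom P\subseteq V\setminus S$ to $[q]$. We write $|P|=|\dom P|$ and always have $|P|\le t/8$.

\begin{definition}[Score]
The \emph{score} $z(P)$ is the fraction of the subsets $J\subseteq S$ of size $t/4-|P|$ for which $P$ extends to a proper $q$-coloring of $G[\dom P\cup J]$.
\end{definition}

The colors that the vertices of $S$ received when they arrived play no role in this definition.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\palette\\
\textbf{Input:} A reference set $S$ of $t$ vertices that have already arrived. At most $t/8$ further vertices are then offered one at a time.
\begin{itemize}
\item Set $q=\chi(G[S])+1$ and $P=\emptyset$.
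\item When $v$ is offered, let $P_c$ be the extension of $P$ that maps $v$ to $c$. If some $c\in[q]$ satisfies
\[
z(P_c)\ge z(P)/(8q),
\]
return the smallest such $c$ and set $P\gets P_c$. Otherwise return \fail\ and keep $P$.
\end{itemize}
\end{minipage}}
\end{center}

A state is \emph{reachable} if some sequence of offers leads to it. A state $P$ with $|P|<t/8$ \emph{refuses} a vertex $v\notin S\cup\dom P$ if offering $v$ in that state would return \fail.

\begin{theorem}\label{thm:verified}
\palette\ has the following properties.
\begin{enumerate}[(i)]
\item Every reachable state $P$ is a proper coloring of $G[\dom P]$.
\item The empty state refuses no vertex.
\item If $S$ is a uniformly random $t$-subset of $V$, then with probability at least $1-n^{-4}$, every reachable state $P$ with $|P|<t/8$ refuses at most $8\cdot10^4\,|P|\,(n/t)\ln n$ vertices.
\end{enumerate}
\end{theorem}

We call $S$ \emph{representative} if the conclusion of (iii) holds. The proof is in Appendix~\ref{app:verified}. Until then we use only these three properties.

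\subsection{Segmenting the Input}\label{sec:segment}

Let $S$ consist of the first $t$ arrivals. A \emph{segment} is a fixed block of $b\le t/8$ consecutive positions after position $t$. Write $w_1,\dots,w_b$ for its vertices, and set
\[
\Lambda=3\cdot10^4\ln n .
\]

\begin{lemma}\label{lem:next}
Condition on a representative $S$ and on $w_1,\dots,w_i$, where $i<b$. Let $P$ be a reachable state with $\dom P\subseteq\{w_1,\dots,w_i\}$. Then $P$ refuses $w_{i+1}$ with probability at most $8\Lambda|P|/t$.
\end{lemma}

\begin{proof}
We have not conditioned on any position between $S$ and the segment. Hence $w_{i+1}$ is uniform over the $n-t-i$ vertices outside $S\cup\{w_1,\dots,w_i\}$. Since $2t<n$, we have $n-t-i\ge n-9t/8\ge n/3$. Now divide the bound in Theorem~\ref{thm:verified}(iii) by $n/3$.
\end{proof}

The lemma suggests passing each refused vertex to another palette. In a segment of length $t/(16\Lambda)$, a palette passes on at most half as many vertices as it colors, in expectation, so $O(\log n)$ palettes are enough. But it takes about $\log^2n$ such short segments to cover the input. This would give a ratio of $O(\log^3 n)$, and the segment lengths would depend on $n$. We next show that $O(\log n)$ palettes are enough even for a segment of length $t/8$.

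\section{$O(\log^2 n)$-Competitive Algorithm}\label{sec:main}

This section proves the upper bound.

\begin{theorem}[Parameter-Free Coloring]\label{thm:main}
There is a deterministic parameter-free online algorithm that always produces a proper coloring. On any $n$-vertex graph $G$ in random order it uses $O(\chi(G)\log^2n)$ colors with probability at least $1-2n^{-3}$, and also in expectation.
\end{theorem}

In a long segment the first several palettes may become useless, since the bound of Lemma~\ref{lem:next} exceeds $1$ once $|P|>t/(8\Lambda)$. What helps is that failures spread only forward in time. A palette must collect vertices \emph{before} it can pass any to its successor. Reaching the $\ell$th palette thus takes a chain of $\ell$ events in the right order, which gains a factor $1/\ell!$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\cascade\\
\textbf{Input:} The vertices of $G$, one at a time.
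\begin{enumerate}[start=0]
\item Give each of the first $16$ vertices its own color.
\item For $t=8,16,32,\dots$, until the input ends:
\begin{itemize}
\item Let $S$ be the set of the first $t$ vertices. Cut positions $2t+1,\dots,4t$ into $16$ segments of length $t/8$.
\item For each segment, create copies $1,2,3,\dots$ of \palette\ with reference set $S$, as they are needed. Each copy has its own $q$ colors, which are used nowhere else.
\item Offer each vertex of the segment to copies $1,2,3,\dots$ in turn, and give it the first color that is returned.
\end{itemize}
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
For every arrival order, \cascade\ produces a proper coloring of $G$.
\end{lemma}

\begin{proof}
The segments partition the positions after $16$. If a segment is nonempty then $2t<n$, and each of its palettes is offered at most $t/8$ vertices, so Theorem~\ref{thm:verified} applies. By (ii), every vertex is accepted by the first empty palette at the latest. Different palettes use disjoint colors, and by (i) each one colors its own vertices properly.
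\end{proof}

\subsection{Number of colors}

Fix a nonempty segment $w_1,\dots,w_b$ with reference set $S$ of size $t$. Let $N_\ell(i)$ be the number of vertices among $w_1,\dots,w_i$ that are colored by palette $\ell$.

\begin{lemma}[Factorial Decay]\label{lem:decay}
If $S$ is representative, then for all $\ell\ge1$ and $0\le i\le b$,
\[
\E[N_\ell(i)\mid S]\le\Big(\frac{8\Lambda}{t}\Big)^{\ell-1}\binom{i}{\ell}.
\]
\end{lemma}

\begin{proof}
The bound is clear if $\ell=1$ or $i=0$. The state of palette $\ell$ after $i$ steps is determined by $S$ and $w_1,\dots,w_i$, and has size $N_\ell(i)$. Palette $\ell+1$ can color $w_{i+1}$ only if this state refuses it. By Lemma~\ref{lem:next},
\[
\E[N_{\ell+1}(i+1)\mid S]\le\E[N_{\ell+1}(i)\mid S]+\frac{8\Lambda}{t}\,\E[N_\ell(i)\mid S].
\]
The lemma follows by induction on $i$, using $\binom{i}{\ell+1}+\binom{i}{\ell}=\binom{i+1}{\ell+1}$.
\end{proof}

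\begin{lemma}[Colors in One Segment]\label{lem:segment}
With probability at least $1-2n^{-4}$, the segment uses at most $6\Lambda(\chi(G)+1)$ colors.
\end{lemma}

\begin{proof}
The set $S$ is representative with probability at least $1-n^{-4}$. Suppose that it is, and let $\ell=\lceil6\Lambda\rceil$. By Lemma~\ref{lem:decay} and $b\le t/8$,
\[
\Pr[N_\ell(b)\ge1\mid S]\le\frac t8\cdot\frac{\Lambda^{\ell-1}}{\ell!}\le n\Big(\frac{e\Lambda}{\ell}\Big)^{\ell}\le n2^{-6\Lambda}\le n^{-4}.
\]
If palette $\ell$ stays empty, then so do all later palettes, by Theorem~\ref{thm:verified}(ii). In that case at most $6\Lambda$ palettes are used, and each has $\chi(G[S])+1\le\chi(G)+1$ colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\cascade\ is deterministic and refers to neither $n$ nor $\chi(G)$. Its coloring is proper by Lemma~\ref{lem:correct}. The number of nonempty segments is at most $\min(n,16\log n)$. By Lemma~\ref{lem:segment} and a union bound, with probability at least $1-2n^{-3}$ the number of colors is at most
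\[
16+96\Lambda(\chi(G)+1)\log n=O(\chi(G)\log^2n).
\]
No execution uses more than $n$ colors, so the bound holds in expectation as well.
\end{proof}

\subsection{Beyond graphs}

The argument uses very little about graphs. Let $\mathcal I$ be a family of subsets of $V$ that contains all singletons and is closed under taking subsets. Call a coloring proper if each color class belongs to $\mathcal I$, and let $\chi(\mathcal I)$ be the fewest colors in a proper coloring of $V$. Suppose the algorithm can test membership in $\mathcal I$ only for sets of elements that have arrived. Hypergraph coloring is one example.

\begin{corollary}
For every such family on $n$ elements arriving in random order, \cascade\ uses $O(\chi(\mathcal I)\log^2n)$ colors in expectation and with probability at least $1-2n^{-3}$.
\end{corollary}

\begin{proof}
The proofs of Theorems~\ref{thm:verified} and~\ref{thm:main} use three facts about proper colorings. They stay proper when restricted to a subset, when the colors are permuted, and when a new element is given a new color. All three hold for $\mathcal I$.
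\end{proof}

\section{Lower Bound on Random-Order Coloring}\label{sec:lower}

We now show that Theorem~\ref{thm:main} is nearly optimal over a wide range of chromatic numbers.

\begin{theorem}[Random-Order Lower Bound]\label{thm:lower}
Let $n$ be sufficiently large and let $\log n\le k\le\sqrt n$. For every randomized online algorithm, even one that knows $n$ and $k$, there is a $k$-colorable $n$-vertex graph on which it uses
\[
\Omega\Big(k\,\big(\log n/\log\log n\big)^2\Big)
\]
colors in expectation under random order.
\end{theorem}

Let $r$ be a large integer; the $o(1)$ terms below are as $r\to\infty$. We first define a random graph on \emph{nodes}, and later replace each node by many vertices.

\begin{definition}[Hosts and Gadgets]
A \emph{host} has $r^2$ disjoint \emph{cells} of nodes. For each \emph{layer} $\ell\in[r]$ and \emph{part} $a\in\{0,\dots,r-1\}$, cell number $h=(\ell-1)r+a+1$ has $n_h=r^{16(r+1-\ell)}$ nodes. Thus $n_1\ge n_2\ge\cdots$. For $h<h'$, each node of cell $h$ is joined to each node of cell $h'$ independently with probability $r^6/n_h$. There are no edges inside a cell.

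A \emph{real gadget} is obtained from a host by keeping each edge independently with probability $1/2$. A \emph{decoy} is obtained from a host by giving each node an independent uniform sign and keeping the edges whose endpoints have opposite signs.
\end{definition}

\begin{definition}[The Hard Graph $G_r$]
Choose $b\in\{0,1\}^r$ uniformly at random.
\begin{enumerate}
\item For each \emph{round} $i\in[r]$ and each $\beta\in\{0,1\}^{i-1}$, generate a gadget $H_\beta$ with fresh randomness. It is real if $\beta$ is a prefix of $b$, and a decoy otherwise. Each round has exactly one real gadget.
\item Let $H_\beta$ and $H_{\beta'}$ belong to rounds $i<i'$, with $\beta$ a prefix of $\beta'$. Join every node in part $a$ of $H_\beta$ to every node in part $a'$ of $H_{\beta'}$, unless
\begin{equation}\label{eq:line}
a'-a\equiv(i'-i)\,\beta'_i\pmod r .
\end{equation}
There are no other edges between gadgets. These edges do not depend on $b$.
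\item Replace each node of round $i$ by $m_i=(2r^9)^{r-i}$ pairwise nonadjacent vertices. Two vertices are adjacent exactly when their nodes are.
\end{enumerate}
\end{definition}

The vertex set of $G_r$ is fixed and has size at most $2^r\cdot r^2\cdot r^{16r}\cdot(2r^9)^r\le r^{26r}$.

We generate the random order by giving each vertex an independent exponential arrival time of rate $1$. A node \emph{arrives} with its first vertex, and its \emph{color} is the color of that vertex. The arrival times of nodes are therefore independent, and exponential with rate $m_i$ in round $i$. Set $T_i=2/m_i$.

Fix an online algorithm. We allow it to see the name and arrival time of each arriving vertex. Once all arrival times and the algorithm's coins are fixed, the colors assigned by time $T$ are determined by the edges among the nodes that have arrived by time $T$.

\begin{lemma}[Few Cycles]\label{lem:cycles}
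Each of the following graphs is a forest with probability at least $1-2r^{-3}$:
\begin{enumerate}[(a)]
\item the subgraph of a host induced by one fixed part;
\item the subgraph of a fixed host of round $i'$ induced by the nodes that arrive by time $T_i$, where $i<i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_{hh'}$ be the edge probability between cells $h$ and $h'$. Consider $\kappa$ cells such that $p_{hh'}\sqrt{n_hn_{h'}}\le\mu$ for every pair of them, and retain each node independently with probability at most $\sigma$. The expected number of $g$-cycles on retained nodes that visit cells $h_1,\dots,h_g$ in this order, with $h_{g+1}=h_1$, is at most
\[
\prod_{s=1}^g\sigma\,n_{h_s}\,p_{h_sh_{s+1}}=\prod_{s=1}^g\sigma\,p_{h_sh_{s+1}}\sqrt{n_{h_s}n_{h_{s+1}}}\le(\sigma\mu)^g .
\]
So a cycle exists with probability at most $\sum_{g\ge3}(\kappa\sigma\mu)^g$.

In (a), distinct cells differ in size by a factor of at least $r^{16}$, so we can take $\kappa=r$, $\mu=r^{-2}$ and $\sigma=1$. In (b), a node arrives by time $T_i$ with probability at most $m_{i'}T_i\le r^{-9}$, so we can take $\kappa=r^2$, $\mu=r^6$ and $\sigma=r^{-9}$. In both cases $\kappa\sigma\mu=1/r$, and the sum is at most $2r^{-3}$.
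\end{proof}

\begin{lemma}[Offline Coloring]\label{lem:offline}
With probability at least $1-2/r$, we have $\chi(G_r)\le6r$.
\end{lemma}

\begin{proof}
It suffices to color the nodes. Color each decoy node by its round and its sign. This uses $2r$ colors, and it is proper because different gadgets of one round are not adjacent.

By Lemma~\ref{lem:cycles}(a), with probability at least $1-2/r$ all $r^2$ parts of the real gadgets are forests. Give part $a$ of the real gadget of round $i$ the label $(b_i,\;(a-ib_i)\bmod r)$. There are $2r$ labels, and the parts of one round have distinct labels. Two parts with the same label in rounds $i<i'$ satisfy~\eqref{eq:line}, since $\beta'_i=b_i$, so no edges join them. Each label therefore induces a forest, and $4r$ further colors suffice.
\end{proof}

We turn to the online algorithm. In the real gadget of round $i$, call a node of cell $h$ \emph{punctual} if it arrives during the window
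\[
\Big(\frac{h}{r^2m_i},\ \frac{h+1}{r^2m_i}\Big].
\]
The windows of round $i$ are disjoint, occur in the order of the cells, and end by time $T_i$. The \emph{leading color} of a cell is the most frequent color among its punctual nodes, with ties broken by a fixed rule. A cell without punctual nodes has no leading color.

Let $\cC_i$ be the set of leading colors of round $i$, so that $|\cC_i|\le r^2$. Let $Y$ be the minimum of $r^3$ and the total number of colors used. The next lemma says that a round needs many leading colors. The one after it says that rounds can share few of them.

\begin{lemma}[One Round]\label{lem:round}
With probability $1-o(1)$, either $Y=r^3$ or $|\cC_i|=r^2$ for all $i\in[r]$.
\end{lemma}

\begin{proof}
A node of cell $h$ is punctual with probability $e^{-h/r^2}(1-e^{-1/r^2})\ge1/(6r^2)$. Since $n_h\ge r^{16}$, a Chernoff bound shows that with probability $1-o(1)$, every cell $h$ of every real gadget has at least $n_h/(12r^2)$ punctual nodes.

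Fix a round and two cells $h<h'$ of its real gadget. Let $U_h$ be the set of punctual nodes of cell $h$ that have its leading color. Call the pair \emph{exceptional} if $|U_h|\ge n_h/(12r^5)$ and at least $n_{h'}/(12r^5)$ punctual nodes of cell $h'$ have no neighbor in $U_h$.

Condition on $b$, the arrival times, the coins, and the edges among the nodes that arrive by the end of the window of cell $h$. This determines $U_h$. The punctual nodes of cell $h'$ arrive later, so each is still joined to each node of $U_h$ independently with probability $r^6/(2n_h)$. If $|U_h|\ge n_h/(12r^5)$, such a node has no neighbor in $U_h$ with probability at most $e^{-r/24}$. By Markov's inequality, the pair is exceptional with probability at most $12r^5e^{-r/24}$. There are at most $r^5$ pairs over all rounds, so with probability $1-o(1)$ none is exceptional.

Suppose both events hold and $Y<r^3$. By the pigeonhole principle, $|U_h|\ge n_h/(12r^5)$ for every cell. If two cells $h<h'$ of one round had the same leading color, no edge would join $U_h$ to $U_{h'}$, and the pair would be exceptional. Hence each round has $r^2$ distinct leading colors.
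\end{proof}

\begin{lemma}[Reuse Across Rounds]\label{lem:reuse}
$\sum_{i=1}^r\E|\cC_i|\le3\,\E[Y]+4r$.
\end{lemma}

\begin{proof}
For a color $c\in\bigcup_i\cC_i$, let $f(c)$ be the first round $i$ with $c\in\cC_i$. Say that $c$ is \emph{reused} in round $i$ if $c\in\cC_i$ and $f(c)<i$. Say that it is \emph{killed} in round $i$ if, in addition, $b_i\ne b_{f(c)}$. Let $R_i$ and $K_i$ be the numbers of colors reused and killed in round $i$.

\emph{A killed color is never a leading color again.} Suppose $c$ is killed in round $i_1$ and belongs to $\cC_{i_2}$ for some $i_2>i_1$. Let $i_0=f(c)$. Choose nodes of color $c$ in the real gadgets of rounds $i_0,i_1,i_2$, say in parts $a_0,a_1,a_2$. They are pairwise nonadjacent, so by~\eqref{eq:line}, modulo $r$,
\[
a_1-a_0\equiv(i_1-i_0)b_{i_0},\qquad a_2-a_0\equiv(i_2-i_0)b_{i_0},\qquad a_2-a_1\equiv(i_2-i_1)b_{i_1}.
\]
It follows that $(i_2-i_1)(b_{i_0}-b_{i_1})\equiv0$. This is impossible, because $b_{i_0}-b_{i_1}=\pm1$ and $0<i_2-i_1<r$. So each color is killed at most once. Since $|\bigcup_i\cC_i|\le Y$, we obtain
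\begin{equation}\label{eq:count}
\sum_i|\cC_i|\le Y+\sum_iR_i\qquad\text{and}\qquad\sum_iK_i\le Y .
\end{equation}

\emph{About half of the reused colors are killed.} Fix $i$, and consider a hybrid experiment in which all gadgets of rounds after $i$ are decoys. In the hybrid, the graph and the identity of the real gadgets depend on $b$ only through $b_1,\dots,b_{i-1}$. So $b_i$ is independent of $(\cC_1,\dots,\cC_i,b_1,\dots,b_{i-1})$, and $R_i-2K_i$ has mean zero.

Couple the hybrid with the true experiment so that they have the same $b$, arrival times, coins and hosts. Let them also agree on every gadget that has the same type in both. Each of the remaining gadgets, of which there are fewer than $r$, is real in one experiment and a decoy in the other.

Consider such a gadget, and suppose that its nodes arriving by time $T_i$ induce a forest in its host. Under independent uniform signs, the edges of a forest have oppositely signed endpoints independently with probability $1/2$. The real gadget and the decoy thus have the same distribution on these nodes, and we couple them to agree there.

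By Lemma~\ref{lem:cycles}(b), the two experiments agree up to time $T_i$ except with probability $2r^{-2}$. When they agree, they have the same value of $R_i-2K_i$, which always lies in $[-r^2,r^2]$. Hence $\E[R_i]\le2\,\E[K_i]+4$ in the true experiment. Summing over $i$ and applying~\eqref{eq:count} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:round}, $\E[Y]+\sum_i\E|\cC_i|\ge(1-o(1))r^3$. With Lemma~\ref{lem:reuse} this gives $\E[Y]\ge(1/4-o(1))r^3$. Let $\mathcal D$ be the distribution of $G_r$ conditioned on $\chi(G_r)\le6r$. By Lemma~\ref{lem:offline} and $Y\le r^3$, the excluded graphs contribute at most $2r^2$ to $\E[Y]$. So for large $r$, every randomized algorithm uses at least $r^3/5$ colors in expectation on a graph drawn from $\mathcal D$.

Now let $r$ be the largest integer with $r^{26r}\le\sqrt n$. Then $r=\Theta(\log n/\log\log n)$, and $6r\le k$ for large $n$. Draw $\lfloor k/(6r)\rfloor$ graphs independently from $\mathcal D$, join every two vertices that lie in different graphs, and add isolated vertices until there are $n$. The result is $k$-colorable.

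Any proper coloring uses disjoint sets of colors on these graphs. Restricted to one of them, the algorithm is a randomized online algorithm for $\mathcal D$, because the rest of the input can be simulated with private coins. The expected number of colors is therefore at least
\[
\Big\lfloor\frac{k}{6r}\Big\rfloor\cdot\frac{r^3}{5}\ge\frac{kr^2}{60},
\]
and some fixed graph in the support attains this bound.
\end{proof}

We have not closed the gap of $(\log\log n)^2$ between Theorems~\ref{thm:main} and~\ref{thm:lower}. The construction also needs $k$ to grow with $n$, so it does not determine the optimal number of colors for constant $k$.

\appendix

\section{Verified Coloring}\label{app:verified}

Here we prove Theorem~\ref{thm:verified}. The main step is a statement about arbitrary set families.

\subsection{A Sampling Lemma}

Let $|V|=n$, let $t<n$ be a positive multiple of $8$, and let $j$ be an integer with $t/8\le j\le t/4$. Fix a family $\cF$ of $j$-subsets of $V$. For $T\subseteq V$ with $|T|\ge j$ and for $v\notin T$, define
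\begin{align*}
Z(T)&=\text{the fraction of $j$-subsets of $T$ that belong to $\cF$},\\
W_v(T)&=\text{the fraction of $(j-1)$-subsets $J$ of $T$ with $J+v\in\cF$}.
\end{align*}

\begin{lemma}[Sampling Lemma]\label{lem:sampling}
Let $x\ge3$, and let $S$ be a uniformly random $t$-subset of $V$. With probability at least $1-8e^{-x}$, either $Z(S)<e^{-x}$ or
\[
\big|\{v\in V\setminus S:\ W_v(S)<Z(S)/8\}\big|\le10^4\,xn/t .
\]
\end{lemma}

Call a pair $(T,v)$ with $v\notin T$ \emph{bad} if $Z(T)\ge e^{-x}/4$ and $W_v(T)<Z(T)/2$. The proof has three steps. First, any one set has few elements whose removal gives a bad pair. Second, along a random chain of sets, few \emph{outside} elements give bad pairs. Third, a change of measure transfers this from the chain to $S$.

\begin{claim}\label{clm:inside}
If $t/2<|T|\le t$, then at most $300x$ elements $v\in T$ make $(T-v,v)$ bad.
\end{claim}

\begin{proof}
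Let $B$ be the set of these elements, and assume $B\ne\emptyset$. Let $\rho=j/|T|$, so that $1/8\le\rho\le1/2$. Splitting the $j$-subsets of $T$ according to whether they contain $v$ gives
\[
Z(T)=\rho\,W_v(T-v)+(1-\rho)\,Z(T-v)\qquad\text{for all }v\in T.
\]
Taking $v\in B$ shows that $Z(T)\ge e^{-x}/8$. Let $J$ be uniform among the members of $\cF$ contained in $T$. For $v\in B$,
\[
\Pr[v\in J]=\frac{\rho\,W_v(T-v)}{\rho\,W_v(T-v)+(1-\rho)Z(T-v)}\le\frac{\rho}{2-\rho}\le\frac{2\rho}{3}.
\]
By Jensen's inequality, $\E\,e^{-|J\cap B|/3}\ge e^{-2\rho|B|/9}$.

On the other hand, $J$ is distributed as a uniform $j$-subset $J_0$ of $T$ conditioned on an event of probability $Z(T)$. By Theorem~\ref{thm:hoeffding} and $1-e^{-1/3}\ge5/18$,
\[
\E\,e^{-|J\cap B|/3}\le\frac{\E\,e^{-|J_0\cap B|/3}}{Z(T)}\le8e^x\Big(1-\frac5{18}\cdot\frac{|B|}{|T|}\Big)^j\le8e^xe^{-5\rho|B|/18}.
\]
Comparing the two bounds gives $\rho|B|/18\le x+\ln8\le2x$. Hence $|B|\le288x$.
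\end{proof}

Let $u_1,\dots,u_n$ be a uniformly random ordering of $V$. Put $S_s=\{u_1,\dots,u_s\}$, and realize $S$ as $S_t$. Let $y_s$ be the number of $v\in V\setminus S_{s-1}$ for which $(S_{s-1},v)$ is bad. All sums over $s$ below range over $t/2<s\le t$. Let $\cE$ be the event
\[
\sum_sy_s\le1100\,xn ,
\]
which is determined by $u_1,\dots,u_t$.

\begin{claim}\label{clm:chain}
$\Pr[\neg\cE]\le2e^{-2x}$.
\end{claim}

\begin{proof}
Let $X_s$ be the indicator that $(S_{s-1},u_s)$ is bad, and let $X=\sum_sX_s$. We bound $X$ by exposing the ordering in each direction.

\emph{Backwards.} The elements $u_{s+1},\dots,u_n$ determine $S_s$ and every $X_{s'}$ with $s'>s$. Given them, $u_s$ is uniform in $S_s$. By Claim~\ref{clm:inside}, the conditional probability that $X_s=1$ is at most $600x/t$. Therefore
\[
\E\,e^X\le\big(1+(e-1)\,600x/t\big)^{t/2}\le e^{516x},
\]
and $\Pr[X>520x]\le e^{-2x}$ by Markov's inequality.

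\emph{Forwards.} The elements $u_1,\dots,u_{s-1}$ determine $y_{s'}$ for $s'\le s$ and $X_{s'}$ for $s'<s$. Given them, $X_s=1$ with probability $y_s/(n-s+1)\ge y_s/n$. The conditional mean of $e^{-X_s}$ is thus at most $1-(1-1/e)\,y_s/n\le e^{-y_s/(2n)}$. Therefore
\[
\E\exp\Big(\sum_s\frac{y_s}{2n}-X\Big)\le1,
\]
and $\sum_sy_s/(2n)>X+2x$ with probability at most $e^{-2x}$.

Outside these two events, $\sum_sy_s\le2n\cdot522x\le1100\,xn$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
By Claim~\ref{clm:chain} and Markov's inequality, with probability at least $1-8e^{-x}$ the set $S$ satisfies $\Pr[\neg\cE\mid S]\le e^{-x}/4$. Fix such an $S$, and assume $Z(S)\ge e^{-x}$.

Let $Q$ be the law of a uniformly random ordering $u_1,\dots,u_t$ of $S$ conditioned on $S_j\in\cF$. The conditioning event has probability $Z(S)$, so $Q(\neg\cE)\le1/4$. Moreover, for $t/2<s\le t$ and every $(s-1)$-subset $T$ of $S$,
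\begin{equation}\label{eq:tilt}
Q(S_{s-1}=T)=\Pr[S_{s-1}=T\mid S]\cdot\frac{Z(T)}{Z(S)}.
\end{equation}

Let $R=\{v\in V\setminus S:W_v(S)<Z(S)/8\}$. Fix $v\in R$ and $t/2<s\le t$. By~\eqref{eq:tilt},
\[
Q\big(Z(S_{s-1})<e^{-x}/4\big)\le\frac{e^{-x}/4}{Z(S)}\le\frac14 .
\]
A uniform $(j-1)$-subset of a uniform $(s-1)$-subset of $S$ is a uniform $(j-1)$-subset of $S$. Hence $\E[W_v(S_{s-1})\mid S]=W_v(S)$, and~\eqref{eq:tilt} also gives
\[
Q\big(Z(S_{s-1})\le2W_v(S_{s-1})\big)\le\frac{\E[2W_v(S_{s-1})\mid S]}{Z(S)}=\frac{2W_v(S)}{Z(S)}<\frac14 .
\]
So with $Q$-probability at least $1/4$, the event $\cE$ holds and the pair $(S_{s-1},v)$ is bad. Summing over $v\in R$ and the $t/2$ values of $s$,
\[
\frac t2\cdot\frac{|R|}{4}\le\E_Q\Big[\mathbf 1_{\cE}\sum_sy_s\Big]\le1100\,xn .
\]
Thus $|R|\le8800\,xn/t$.
\end{proof}

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:verified}]
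Since $G[S]$ is $q$-colorable, $z(\emptyset)=1$. Each accepted vertex divides the score by at most $8q$, and $8q\le8(t+1)\le n^2$. So every reachable state satisfies
\begin{equation}\label{eq:score}
z(P)\ge n^{-2|P|}>0 .
\end{equation}
In particular $P$ extends to a proper coloring, which proves (i).

For (ii), let $v\notin S$. Color $v$ with color $1$, and color $G[S]$ properly with the other $q-1$ colors. This shows that the state mapping $v$ to $1$ has score $1$, so the empty state accepts $v$.

For (iii), we take a union bound over a collection of families that does not depend on $S$. Consider any integer $q'\le n$ and any map $P$ from a $p$-subset of $V$ to $[q']$, where $1\le p<t/8$. Let $j=t/4-p$, and let $\cF_{q',P}$ consist of the $j$-subsets $J\subseteq V$ for which $P$ extends to a proper $q'$-coloring of $G[\dom P\cup J]$. Apply Lemma~\ref{lem:sampling} to this family with $x=8p\ln n$. For each $p$ there are at most $n^{2p+1}\le n^{3p}$ pairs $(q',P)$. As $n>16$, the conclusion of the lemma holds for all of them except with probability
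\[
\sum_{p\ge1}n^{3p}\cdot8n^{-8p}\le16n^{-5}\le n^{-4}.
\]

Suppose it holds for all of them. Let $P$ be a reachable state with $1\le|P|=p<t/8$; the case $p=0$ is (ii). For the family $\cF_{q,P}$ we have $Z(S)=z(P)$, which is at least $e^{-x}$ by~\eqref{eq:score}. Let $v$ be a vertex that $P$ refuses. If $J+v\in\cF_{q,P}$ for a $(j-1)$-subset $J$ of $S$, then for some color $c$ the state $P_c$ extends properly to $J$. Therefore
\[
W_v(S)\le\sum_{c=1}^qz(P_c)<q\cdot\frac{z(P)}{8q}=\frac{Z(S)}{8}.
\]
By the conclusion of Lemma~\ref{lem:sampling}, there are at most $10^4\,xn/t=8\cdot10^4\,p\,(n/t)\ln n$ such vertices.
\end{proof}

\end{document}
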